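\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[Computing decompositions of symmetric tensors]
{On computing the decomposition of symmetric tensors of subgeneric rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that, for fixed $n$, the Waring decomposition of a random tensor in
$S^d\C^{n+1}$ can be computed in polynomial time, provided that its rank is at most
$1-\eps$ times the generic rank. The linear forms may be drawn from any continuous
density with a suitably decaying tail, and the algorithm need not know this density.
The catalecticant method stops at the fraction $(n+1)/2^n$ of the generic rank.
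The result extends to all rational homogeneous and all smooth projective toric
varieties. The proof combines a quantitative Alexander--Hirschowitz theorem, valid on
every projective manifold, with Yau's solution of the Calabi conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $S^d\C^{n+1}$ be the space of forms of degree $d$ in $n+1$ variables. A Waring
decomposition of a form $f$ is a shortest expression
\begin{equation}\label{eq:waring}
f=\sum_{i=1}^r \ell_i^{\,d},\qquad \ell_i\in\C^{n+1},
\end{equation}
and its length $r$ is the rank of $f$. Put
\[
r_{d,n}=\frac1{n+1}\binom{n+d}{d}.
\]
For $d\ge5$ the general form has rank $\lceil r_{d,n}\rceil$, by Alexander and
Hirschowitz \cite{AH}. Completing work of Ballico, Chiantini--Ciliberto and Mella,
Chiantini, Ottaviani and Vannieuwenhoven \cite{COV} showed that for $d\ge3$ the
general form of rank $r<r_{d,n}$ determines its summands, with three exceptions, all
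in degree at most $6$.

In applications the summands are the parameters to be estimated, so one wants to
know whether they can also be found. Sylvester's catalecticant method finds them up
to a rank of about $\binom{n+\lfloor d/2\rfloor}{n}$; see \cite{IK}. For large $d$
this is the fraction $(n+1)/2^n$ of the range in which they are unique. Our main
result replaces this fraction by $1-\eps$.

\begin{thm}\label{thm:main}
Fix $n\ge1$ and $\eps>0$. There are a randomized algorithm and a constant $A$ with
the following property. Let $p$ be any continuous probability density on $\C^{n+1}$
with $p(\ell)=O(|\ell|^{-2n-3})$ at infinity. Let $\ell_1,\dots,\ell_r$ be
independent with density $p$, where
\[
1\le r\le(1-\eps)\,r_{d,n},
\]
and let $f$ be as in \eqref{eq:waring}. Given $r$, an integer $b\ge1$, and the
coefficients of $f$ up to an error $2^{-(d+b)^A}$, the algorithm returns the set of
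summands $\ell_i^{\,d}$ up to an error $2^{-b}$, using a number of bit operations
polynomial in $d+b$. For every $p$, the probability of failure tends to $0$ as
$d\to\infty$, uniformly in $r$ and $b$.
\end{thm}

By \cite{COV}, for $d\ge7$ the expression that is recovered is almost surely the
only Waring decomposition of $f$. The bound on $r$ is asymptotically optimal,
because for $r>r_{d,n}$ the summands are not determined by $f$. Thus, in a fixed
number of variables, efficient recovery and uniqueness have the same asymptotic
threshold, whichever density is used to give a meaning to the word ``general''.

The proof uses little about $\Pj^n$, and the theorem has the following geometric
form. Let $X\subset\Pj^M$ be a smooth irreducible variety of dimension $n\ge1$, and
let $\vol$ be its Fubini--Study volume, normalized by $\vol(X)=\deg X$. The expected
generic rank of $v_d(X)$ is asymptotic to
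\[
r_d(X)=\frac{d^n\deg X}{(n+1)!}.
\]
A nonzero vector $\ell$ in the affine cone over $X$ is described by a point of $X$,
a phase, and $t=\log|\ell|$. We call a probability law on the cone \emph{admissible}
if its density with respect to $\vol$, the uniform phase and $dt$ is continuous and
$O(e^{-|t|})$. We say that $X$ \emph{has affine charts} if it is defined over
$\mathbb Q(\sqrt{-1})$ and is covered, over this field, by open sets isomorphic to
affine space. Segre--Veronese varieties, Grassmannians, the other rational
homogeneous varieties and smooth projective toric varieties, in their standard
embeddings, have affine charts.

\begin{thm}\label{thm:general}
Assume that $X$ has affine charts. The conclusion of Theorem \ref{thm:main} holds
for sums of the $d$-th powers of $r\le(1-\eps)r_d(X)$ independent vectors drawn from
any admissible law. The algorithm depends only on $X$ and $\eps$.
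\end{thm}

The geometric input is a quantitative form of the Alexander--Hirschowitz theorem,
for which no charts are needed. We represent points by unit vectors and use the
Bombieri norm on forms. A form is \emph{singular} at $x\in X$ if its restriction to
$X$ vanishes to order two at $x$.

\begin{thm}\label{thm:AH}
Let $X\subset\Pj^M$ be smooth and irreducible of dimension $n\ge1$, and let
$\theta<1$. Let $x_1,\dots,x_r$ be independent points of $X$, uniform with respect
to $\vol$, where $r\le\theta\, r_d(X)$. With probability tending to $1$ as
$d\to\infty$, there is for every $i$ a form $g_i$ of degree $d$ that is singular at
all the $x_j$ with $j\ne i$ and satisfies
\[
g_i(x_i)=1,\qquad \|g_i\|\le\exp\bigl(d^{\,1-1/(30n)}\bigr).
\]
\end{thm}

Sylvester's method has been extended in several ways: by Koszul flattenings
\cite{OO}, by equations of secant varieties \cite{LMR}, and by moment matrix
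extension \cite{BCMT}. The last of these applies in every rank, but in general it
requires solving a large polynomial system. The costs of the catalecticant and
extension methods are studied in \cite{GKT} and \cite{SLK}. For fixed $n$, the
polynomial time guarantees in these works do not go beyond the rank
$(2^{-n}+o(1))\binom{n+d}{d}$. For $n\ge4$ there is also a structural obstacle.
Every form has cactus rank at most $(2^{1-n}+o(1))\binom{n+d}{d}$ by \cite{BR}, and
the lower bounds given by flattenings are lower bounds for the cactus rank
\cite{Gal}. Hence, in the upper part of the range of Theorem \ref{thm:main}, no
flattening even detects the rank of $f$. The opposite regime, with $d$ fixed and
$n$ large, is studied in \cite{KMW} for general tensors and in \cite{MSS,Spec} for
random ones.

Our algorithm finds the summands in order of decreasing size. The numbers
$\log|\ell_i|^d$ are spread over a range of order $d$, so that few summands have
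nearly the same size. Those that are much larger than the current size are already
known approximately, and are eliminated by forms singular at the approximations.
Those that are much smaller are noise. The few that remain can be located with a
catalecticant of small degree. This works if the elimination loses only a factor
$\exp(d^{1-c})$, which is what Theorem \ref{thm:AH} provides for uniformly
distributed points. An arbitrary admissible law is reduced to this case by
re-embedding $X$, using theorems of Yau and Tian.

Several ingredients come from elsewhere. Successive decoding of terms of graded size
is the principle of the sparse superposition codes of Joseph and Barron \cite{JB}.
The function $\Psi$ of section \ref{sec:step} is a version of Capon's spectral
estimator \cite{Capon}. The Voronoi degeneration in section \ref{sec:AH} is that of
Draisma \cite{Dra}. The relation between interpolation determinants at random
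points and the Calabi--Yau equation was developed by Berman \cite{Ber}.

We do not reach the last $\eps r_{d,n}$ subgeneric ranks. The result is
probabilistic: it does not assert success on a Zariski open set, and it does not
certify uniqueness for a specific tensor. The exponent in the running time depends
on $n$, and we make no claim of practicality.

Section \ref{sec:prelim} collects elementary estimates. Theorem \ref{thm:AH} is
proved in section \ref{sec:AH}. Section \ref{sec:step} analyzes one step of the
recovery. In section \ref{sec:alg} we assemble the algorithm and prove Theorems
\ref{thm:general} and \ref{thm:main}.

\section{Jets and small values of forms}\label{sec:prelim}

Throughout, $d$ is large. The letters $C$ and $c$ denote positive constants that may
change from line to line. They may depend on $X$, $\theta$, $\eps$ and the law, but
not on $d$. ``With high probability'' means with probability tending to $1$.

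Let $H_k$ be the space of forms of degree $k$ on $\C^{M+1}$. In the Bombieri norm,
which is unitarily invariant, the monomials are orthogonal and
$\|z^\alpha\|^2=\alpha!/k!$. By apolarity, $\sum\ell_i^{\,d}$ is the functional
$F\mapsto\sum F(\ell_i)$ on $H_d$, and we give it the dual norm. For unit vectors
$x,z$ put
\[
\delta(x,z)=\bigl(1-|\langle x,z\rangle|^2\bigr)^{1/2},\qquad
K_z=\langle\,\cdot\,,z\rangle\in H_1 .
\]
Then $\delta$ is a metric on $\Pj^M$. A small ball $B(y,R)$ of $X$ has volume
$(1+o(1))R^{2n}$. We will constantly use the standard relations
\[
|F(x)|\le\|F\|,\qquad \|FG\|\le\|F\|\,\|G\|,\qquad
|K_z^k(x)|\le e^{-k\delta(x,z)^2/2}.
\]

For $x\in X$ choose an orthonormal basis $x,v_1,\dots,v_n$ of the affine tangent
space. The \emph{jet} of $F$ at $x$ is
$j_xF=(F(x),\partial_{v_1}F(x),\dots,\partial_{v_n}F(x))$, so that $F$ is singular
at $x$ exactly when $j_xF=0$. If $\deg F\le d$, the first and second derivatives of
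$F$ on the unit ball are bounded by $d\|F\|$ and $d^2\|F\|$. Consequently, for
suitable choices of the bases,
\begin{equation}\label{eq:lip}
|j_xF-j_zF|\le Cd^2\delta(x,z)\|F\|,
\end{equation}
and, by Taylor's formula,
\begin{equation}\label{eq:taylor}
|F(x)|\le Cd^2\delta(x,z)^2\|F\|\qquad\text{if $F$ is singular at $z$.}
\end{equation}

\begin{lemma}\label{lem:jet}
Let $\deg g\le d$, $g(x)=1$, $m\ge1$ and $\xi\in\C^{n+1}$. There is $h\in H_m$ with
$j_x(gh)=\xi$ and $\|h\|\le Cd\|g\|\,|\xi|$.
\end{lemma}
\begin{proof}
Take $h=K_x^{m-1}\bigl(\xi_0K_x+\sum_l(\xi_l-\xi_0\partial_{v_l}g(x))K_{v_l}\bigr)$.
\end{proof}

\begin{lemma}\label{lem:small}
The following hold for all $t\ge1$.
\begin{enumerate}[(i)]
\item Let $\deg g\le d$ and $\|g\|\le1$. Let $R$ be small, $L\ge dR^2+1$ and
$|g(y)|\ge e^{-L}$. Then $|g|\ge e^{-CLt}$ on $B(y,R)$, outside a subset of relative
volume at most $Ce^{-t}$.
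\item Let $S\subset X$ be finite, and let $s\ge1$ satisfy $s^n\ge n!\,|S|$. There is
$h\in H_s$ of norm $1$, independent of $t$ and vanishing on $S$, such that
$|h|\ge e^{-Cst}$ on $X$ outside a subset of volume at most $Ce^{-t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two known estimates. If $\psi<1$ is plurisubharmonic in the unit ball of
$\C^n$ and $\psi(0)=0$, then the integral of $e^{-\psi}$ over the ball of radius
$1/2$ is at most $C$ \cite[Theorem 4.4.5]{Hor}. If $\omega$ is the Fubini--Study
form, there is $\alpha>0$ such that $\int_Xe^{-\alpha(\varphi-\sup\varphi)}\le C$
for every $\omega$-plurisubharmonic function $\varphi$
\cite[Proposition 2.1]{Tian87}.

(i) On a coordinate ball of radius $4R$ about $y$, the holomorphic function
$g/K_y^{\deg g}$ is bounded by $e^{CdR^2}$. Apply the first estimate to
$\psi=(CL)^{-1}\log|g/(g(y)K_y^{\deg g})|$, and use Markov's inequality.

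(ii) Choose unitary coordinates such that $z_0,\dots,z_n$ have no common zero on
$X$. They define a surjection $X\to\Pj^n$. Since $\binom{s+n}{n}>|S|$, some form
$h(z_0,\dots,z_n)$ of degree $s$ and norm $1$ vanishes on $S$. Its mean square on
the unit sphere of $\C^{n+1}$ is $\binom{s+n}{n}^{-1}$, so $\sup_X|h|\ge C^{-s}$.
Apply the second estimate to $\varphi=s^{-1}\log|h|$.
\end{proof}

\section{Forms singular at almost the maximum number of random points}
\label{sec:AH}

The proof of Theorem \ref{thm:AH} has two parts. In section \ref{sec:flat} we treat
a typical point in a flat local model. In section \ref{sec:global} we transfer the
result to $X$ and pass from a typical point to all points.

\subsection{The local model}\label{sec:flat}
Give the polynomials on $\C^n$ the Fock norm, in which the monomials
$W^\alpha/\sqrt{\alpha!}$ are orthonormal.

\begin{prop}\label{prop:flat}
Let $\theta<1$, let $v$ be a large integer, and let $k\le\theta v^n/(n+1)!$. Let
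$W_0,\dots,W_k$ be independent and uniform in the ball $|W|^2\le v$. With
probability at least $1-v^{-1/4}$, there is a polynomial $q$ of degree at most $v$
and norm $1$ that is singular at $W_1,\dots,W_k$ and satisfies
\[
|q(W_0)|\,e^{-|W_0|^2/2}\ge\exp(-v^{5/6}).
\]
\end{prop}

\begin{proof}
Fix $\theta<\theta'<1$, and extend the sample to $W_1,\dots,W_{k'}$, where
$k'=\lfloor\theta'v^n/(n+1)!\rfloor$. Let $\beta(W)\le1$ be the maximum of
$|q(W)|e^{-|W|^2/2}$ over the polynomials of degree at most $v$ and norm at most $1$
that are singular at $W_1,\dots,W_k$. Put
$E_\alpha(W)=W^\alpha e^{-|W|^2/2}/\sqrt{\alpha!}$. Consider the matrix with columns
indexed by $|\alpha|\le v$ that has, for every $j=1,\dots,k'$, the $n+1$ rows
\[
E_\alpha(W_j)\cdot(1,\ \alpha_1/v,\ \dots,\ \alpha_n/v)^T .
\]
Almost surely no coordinate of $W_j$ vanishes, and then these rows express the
condition of being singular at $W_j$. All rows have norm at most $1$. The volume $V$
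that they span is the product of the distances of each row from the span of the
preceding ones. For $j>k$, this distance is at most $\beta(W_j)$ for the first row
of $W_j$. Hence
\begin{equation}\label{eq:vol}
\sum_{j>k}-\log\beta(W_j)\le-\log V .
\end{equation}
We bound $V$ from below by one maximal minor.

The vectors $p_j=(|W_{j,1}|^2,\dots,|W_{j,n}|^2)$ are uniform in the simplex
$\{p\ge0,\ \sum_l p_l\le v\}$. The phases of the coordinates are uniform and
independent of each other and of the $p_j$. Let $u=\lceil\sqrt v\rceil$, and
consider the cubes $Q=u\gamma+[0,u)^n$, with $\gamma\in\mathbb Z_{\ge1}^n$, that
are contained in the simplex. They cover all but a fraction $O(v^{-1/2})$ of it.
Each cube contains on average at most $\theta'u^n/(n+1)$ of the $p_j$. By
Chernoff's inequality and a union bound, the following event $\mathcal E$ has
probability $1-O(1/v)$:
\begin{itemize}
\item every cube contains at most $\kappa=\lfloor u^n/(n+1)\rfloor$ of the $p_j$;
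\item at most $Ck'v^{-1/2}$ of the $p_j$ lie in no cube;
\item all coordinates of all the $p_j$ are at least $v^{-n}$.
\end{itemize}
Fix $p_1,\dots,p_{k'}$ in $\mathcal E$. The number of cubes times $\kappa$ exceeds
$k'$. So we can assign to every $j$ a cube $Q(j)$, which is the cube containing
$p_j$ if there is one, in such a way that each $Q$ receives $k_Q\le\kappa$ indices.

By Laface and Postinghel \cite{LP}, the embedding of $(\Pj^1)^n$ of multidegree
$(u-1,\dots,u-1)$ has no defective secant variety when $u\ge4$. Therefore $k_Q$
general double points of the torus impose independent conditions on the monomials
with exponents in $Q$. Choose a set $A_Q$ of $(n+1)k_Q$ lattice points of $Q$ such
that
\[
P_Q=\det\bigl[W_j^\alpha\,(1,\alpha_1,\dots,\alpha_n)^T\bigr]
_{Q(j)=Q,\ \alpha\in A_Q}
\]
is a nonzero polynomial in the $W_j$. Let $P$ be the analogous determinant formed
with all $j$ and all $\alpha\in\bigcup_Q A_Q$. It has integer coefficients.

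Every term in the expansion of $P$ is a multiple of
$\prod_\alpha W_{j(\alpha)}^{\alpha}$, where $\alpha\mapsto j(\alpha)$ takes each
value $n+1$ times. Let $c_Q$ be the barycenter of the lattice points of $Q$, and
give the variables $W_j$ the weight vector $c_{Q(j)}$. The weight of the term is
\[
\sum_\alpha\langle c_{Q(j(\alpha))},\alpha\rangle
=\text{const}-\tfrac12\sum_\alpha|\alpha-c_{Q(j(\alpha))}|^2 .
\]
It is largest exactly when $\alpha\in Q(j(\alpha))$ for all $\alpha$. The terms with
this property add up to $\pm\prod_QP_Q\ne0$. Thus some vertex of the Newton polytope
of $P$ is given by an assignment with $\alpha\in Q(j(\alpha))$ for all $\alpha$, and
its coefficient is a nonzero integer.

By Jensen's formula, the mean of $\log|P|$ over the phases is at least the logarithm
of the modulus of any vertex term. Restoring the normalizing factors of the rows
and columns, we obtain
\begin{equation}\label{eq:mahler}
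\mathbb E_{\rm phases}\log V\ \ge\
\sum_\alpha\log|E_\alpha(W_{j(\alpha)})|-nk'\log v .
\end{equation}
Writing $p_l=|W_l|^2$, Stirling's formula and $\log x\le x-1$ give
\[
-\log|E_\alpha(W)|^2=\sum_l(p_l-\alpha_l\log p_l+\log\alpha_l!)
\le\sum_l\frac{(\alpha_l-p_l)^2}{p_l}+C\log v .
\]
If $p$ and $\alpha$ lie in the same cube, then $p_l\ge u\ge|\alpha_l-p_l|$, and the
right side is at most $C\sqrt v$. For the remaining $O(k'v^{-1/2})$ terms of
\eqref{eq:mahler}, the middle expression is at most $Cv\log v$. Hence
\[
\mathbb E\bigl[\mathbf 1_{\mathcal E}\cdot(-\log V)\bigr]\le Ck'\sqrt v\log v .
\]
Since $k'-k\ge ck'$, it follows from \eqref{eq:vol} and Markov's inequality that,
for some $j>k$,
\[
\Pr\bigl[\beta(W_j)<\exp(-v^{5/6})\bigr]\le Cv^{-1/3}\log v+O(1/v)\le v^{-1/4}.
\]
Finally, $\beta(W_0)$ has the same law as $\beta(W_j)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:AH}}\label{sec:global}
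Write $d=a+3m$, where $m$ is the integer part of a small constant multiple of $d$,
chosen so that $\theta(d/a)^n$ stays below a constant smaller than $1$. Put
$v=\lfloor\sqrt a\rfloor$ and $\rho=\frac14\sqrt{v/a}$. For a finite set
$Z\subset X$, call $x\in X$ \emph{good for $Z$} if some $g\in H_a$ with $g(x)=1$ and
$\|g\|\le\exp(2v^{5/6})$ is singular at all points of $Z\cap B(x,\rho)$.

\begin{lemma}\label{lem:good}
Let $Z$ consist of at most $r$ independent uniform points, and let $x$ be a further
one. Then $x$ is good for $Z$ with probability $1-O(d^{-1/8})$.
\end{lemma}
\begin{proof}
Fix $y\in X$. Choose unitary coordinates in which $y=e_0$ and the affine tangent
space is spanned by $e_0,\dots,e_n$. Use $W=\sqrt a\,(z_1,\dots,z_n)/z_0$ as a local
coordinate on $X$, and let $B_y$ be the neighborhood $|W|^2\le v$ of $y$. It
contains $B(y,2\rho)$ and has volume $(1+o(1))(v/a)^n$. On it, $\vol$ is a multiple
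of the Lebesgue measure up to a factor $1+o(1)$. By rejection sampling and
Chernoff's inequality, outside an event of probability $O(1/v)$ we may regard
$Z\cap B_y$ as a subset of $\lfloor\theta_1v^n/(n+1)!\rfloor$ independent
Lebesgue-uniform points, for a constant $\theta_1<1$.

If $\deg q\le v$, then $z_0^a\,q(W)$ is a form of degree $a$. Its norm is at most
$C$ times the Fock norm of $q$, because
$a^{|\alpha|}(a-|\alpha|)!/a!\le(1-v/a)^{-v}\le C$. On $B_y$ we have
$|z_0|^{-2}=1+|W|^2/a+O(v^2/a^2)$, so that $|z_0|^a\ge c\,e^{-|W|^2/2}$. By
Proposition \ref{prop:flat}, the probability that $x$ lies in $B(y,\rho)$ and is not
good is at most $Cv^{-1/4}\rho^{2n}$. Now cover $X$ with $O(\rho^{-2n})$ balls of
radius $\rho$.
\end{proof}

Let $\beta_Z(x)$ be the maximum of $|g(x)|$ over the forms $g\in H_d$ of norm at
most $1$ that are singular on $Z$. From now on $Z=\{x_1,\dots,x_r\}$.

\begin{lemma}\label{lem:most}
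With high probability, $\beta_Z\ge\exp(-d^{\,1-1/(17n)})$ outside a set of volume at
most $2d^{-1/16}$.
\end{lemma}
\begin{proof}
Let $E$ be the set of those $x_i$ that are not good for $Z\setminus\{x_i\}$. By
Lemma \ref{lem:good} and Markov's inequality, with high probability
$|E|\le rd^{-1/16}$, and the points of $X$ that are not good for $Z$ have volume at
most $d^{-1/16}$. Assume that this is so.

Let $x_i\notin E$, and let $g$ be a form showing that $x_i$ is good. Given a jet
$\xi$ of norm $1$, take $h\in H_m$ from Lemma \ref{lem:jet}. The form
$ghK_{x_i}^m\in H_{a+2m}$ has jet $\xi$ at $x_i$ and norm at most $\exp(5v^{5/6})$.
It is singular at the other points of $Z\cap B(x_i,\rho)$. Its jets at the remaining
points of $Z$ are at most $e^{-cv}$, because $m\rho^2\ge cv$. As $r$ is polynomial
in $v$, a Neumann series shows that the map taking a form in $H_{a+2m}$ to its jets
on $Z\setminus E$ has a right inverse of norm at most $\exp(6v^{5/6})$.

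Now let $x$ be good for $Z$, with corresponding form $g$. The jets of $gK_x^{2m}$ on
$Z$ are at most $e^{-cv}$. Subtracting a form of norm $o(1)$, we obtain
$F\in H_{a+2m}$ that is singular on $Z\setminus E$, with $|F(x)|\ge1/2$ and
$\|F\|\le e^{v}$. Apply Lemma \ref{lem:small}(ii) to $E$, with
$s=\lceil Cd^{\,1-1/(16n)}\rceil$ and $t=2\log d$, and let $h$ be the resulting
form. Then $Fh^2K_x^{m-2s}\in H_d$ is singular on $Z$. Unless $x$ belongs to a set
of volume at most $1/d$, this gives $\beta_Z(x)\ge\exp(-v-Cs\log d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AH}]
Put $R=d^{-1/(50n)}$. Balls of radius $R$ have volume of order $d^{-1/25}$. So, when
the conclusion of Lemma \ref{lem:most} holds, each of them contains a point $y$ with
$\beta_Z(y)\ge\exp(-d^{\,1-1/(17n)})$. Apply Lemma \ref{lem:small}(i) on $B(y,2R)$
to a form attaining $\beta_Z(y)$, with $L=5d^{\,1-1/(25n)}$ and $t=(n+1)\log d$.
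Summing over a cover of $X$ by $O(R^{-2n})$ balls, we find
\begin{equation}\label{eq:star}
\vol\bigl\{x:\ \beta_Z(x)<\exp(-d^{\,1-1/(30n)})\bigr\}\le Cd^{-n-1}.
\end{equation}
If \eqref{eq:star} holds for $Z$, it holds for every $Z_i=Z\setminus\{x_i\}$. Since
$x_i$ is independent of $Z_i$, the probability that \eqref{eq:star} holds for $Z_i$
while $\beta_{Z_i}(x_i)<\exp(-d^{\,1-1/(30n)})$ is $O(d^{-n-1})$. There are $O(d^n)$
indices $i$, and the theorem follows.
\end{proof}

\section{Locating the summands of a given size}\label{sec:step}

This section is deterministic. We assume that $X$ has affine charts, and
``rational'' means defined over $\mathbb Q(\sqrt{-1})$. Consider a functional
\[
f(F)=\sum_{j=1}^rw_jF(x_j),\qquad F\in H_d,
\]
with $x_j\in X$, $r\le Cd^n$ and $2^{-d^2}\le|w_j|\le2^{d^2}$. Write $d=a+6m$ with
$m=\lfloor\eps d/(100n)\rfloor$, and define $\Lambda$ and $R$ by
\[
\Lambda=2^{\lceil2d^{\,1-1/(30n)}\rceil},\qquad e^{-mR^2/2}=\Lambda^{-14}.
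\]
Every polynomial in $d$ is $\Lambda^{o(1)}$. For a rational number $\nu>0$, the
\emph{band at level $\nu$} is the set of the $x_j$ with
$\nu\Lambda^{-14}\le|w_j|\le\nu\Lambda^{14}$. We make two assumptions.
\begin{enumerate}
\item[(H1)] For every $i$ there is $g_i\in H_a$, singular at all $x_j$ with
$j\ne i$, such that $g_i(x_i)=1$ and $\|g_i\|\le\Lambda$.
\item[(H2)] For every $i$ there is $G_i\in H_m$, vanishing at all points
$x_j\ne x_i$ of the band that lie in $B(x_i,2R)$, such that $G_i(x_i)=1$ and
$\|G_i\|\le\Lambda$.
\end{enumerate}
By (H1) and \eqref{eq:taylor}, the $x_j$ are at mutual distance at least
$\Lambda^{-1}$.

\begin{lemma}\label{lem:perturb}
Let $x_j'\in X$ satisfy $\delta(x_j',x_j)\le\Lambda^{-4}$ for all $j$. For every $i$
there is $g\in H_{a+m}$, singular at all $x'_j$ with $j\ne i$, such that $g(x'_i)=1$
and $\|g\|\le\Lambda^3$.
\end{lemma}
\begin{proof}
By (H1) and Lemma \ref{lem:jet}, the map taking a form in $H_{a+m}$ to its jets at
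the $x_j$ has a right inverse of norm at most $\Lambda^{2+o(1)}$. By \eqref{eq:lip},
moving the points changes this map by at most $\Lambda^{-4+o(1)}$. So the new map
also has a right inverse of norm at most $\Lambda^{2+o(1)}$.
\end{proof}

A set $Z$ of rational points of $X$ is \emph{$\nu$-accurate} if it can be written as
$Z=\{z_j:j\in J\}$, with $J\subset\{1,\dots,r\}$, in such a way that
\[
\delta(z_j,x_j)\le\min\{\Lambda^{-4},\ \nu/|w_j|\}\quad(j\in J),\qquad
|w_j|\le\nu\quad(j\notin J).
\]
The empty set is $2^{d^2}$-accurate. The aim of this section is the following
result.

\begin{prop}\label{prop:step}
Assume \textup{(H1)} and \textup{(H2)}. From a $\nu$-accurate set $Z$ and a rational
functional $\tilde f$ with $\|\tilde f-f\|\le\nu\Lambda^{-14}$, one can compute in
polynomial time a $(\nu/\Lambda)$-accurate set. Its points have bit size
$O(d^2+|\log\nu|)$.
\end{prop}

\subsection{A regularized catalecticant}
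Put $\sigma=\nu\Lambda^{-13}$.

\begin{lemma}\label{lem:key}
Let $z\in X$, and let $i$ be an index. Let $F$ be singular at $z_j$ for all
$j\in J\setminus\{i\}$. Let $G$ vanish at all points $x_j\ne x_i$ of the band that
lie in $B(z,R)$. If $\Phi=FGK_z^m$ has degree $d$, then
\[
|\tilde f(\Phi)-w_i\Phi(x_i)|\le\sigma\|F\|\,\|G\| .
\]
If the hypotheses hold with no index excepted, then
$|\tilde f(\Phi)|\le\sigma\|F\|\,\|G\|$.
\end{lemma}
\begin{proof}
For every $j$ that is not excepted, \eqref{eq:taylor} and the definition of accuracy
give
\[
|w_jF(x_j)|\le Cd^2\min\{|w_j|,\ \nu^2/|w_j|\}\,\|F\| .
\]
The minimum is always at most $\nu$, and outside the band it is at most
$\nu\Lambda^{-14}$. In the band, either $G(x_j)=0$ or
$|K_z^m(x_j)|\le\Lambda^{-14}$. Hence the total error is at most
$(Cd^2r+1)\nu\Lambda^{-14}\|F\|\,\|G\|$.
\end{proof}

For $z\in X$, let $Z_z$ be obtained from $Z$ by deleting the point within distance
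$\Lambda^{-3}$ of $z$, if there is one. There is at most one such point. Let
$I_z\subset H_{d-3m}$ be the space of forms singular on $Z_z$. Consider the
catalecticant
\[
\phi_z\colon H_{3m}\to I_z^*,\qquad \phi_z(h)(F)=\tilde f(Fh),
\]
and define
\[
\Psi(z)=\min\Bigl\{\bigl(\|\phi_z(h)\|^2+\sigma^2\|h\|^2\bigr)^{1/2}:\
h\in H_{3m},\ h(z)=1\Bigr\}.
\]
This function is large at the heavy points, and is large only near the $x_j$.

\begin{lemma}\label{lem:psi}
We have the following two estimates.
\begin{enumerate}[(i)]
\item $\Psi(x_i)\ge|w_i|\Lambda^{-5}$ for every $i$.
\item $\Psi(z)\cdot\min_j\delta(z,x_j)\le\sigma\Lambda^2$ for every $z\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Here $Z_{x_i}=\{z_j:j\in J\setminus\{i\}\}$. By Lemma \ref{lem:perturb} there is
$g\in H_{a+m}$, singular on this set, with $g(x_i)=1$ and $\|g\|\le\Lambda^3$. The
form $gG_iK_{x_i}^m$ belongs to $I_{x_i}$ and has norm at most $\Lambda^4$. Let
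$h(x_i)=1$. Lemma \ref{lem:key}, with $F=gh$ and $G=G_i$, gives
\[
|w_i|\le\Lambda^4\bigl(\|\phi_{x_i}(h)\|+\sigma\|h\|\bigr).
\]

(ii) Put $\delta_0=\min_j\delta(z,x_j)$. We may assume that $\delta_0>0$. Let $S$ be
the part of the band in $B(z,R)$. We construct $G\in H_{2m}$ with $G(z)=1$ and
$\|G\|\le4r\Lambda/\delta_0$, which vanishes on $S$, and also at $x_i$ if $z_i$ was
deleted. Let $L_i$ be a linear form of norm $1$ with $L_i(x_i)=0$ and
$|L_i(z)|=\delta(z,x_i)$. There are three cases.
\begin{itemize}
\item A point $z_i$ was deleted. Then $\delta(z,x_i)\le2\Lambda^{-3}$, so
$|G_i(z)|\ge1/2$ by \eqref{eq:lip}. Take a multiple of $G_iL_iK_z^{m-1}$.
\item No point was deleted, and $|G_i(z)|\ge1/(2r)$ for some $x_i\in S$. Again take
a multiple of $G_iL_iK_z^{m-1}$.
\item Otherwise, $G'=K_z^m-\sum_{x_i\in S}K_z^m(x_i)G_i$ vanishes on $S$ and
satisfies $|G'(z)|\ge1/2$. Take a multiple of $G'K_z^m$.
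\end{itemize}
In each case we have used $S\subset B(x_i,2R)$. For $h=GK_z^m$, Lemma \ref{lem:key}
gives $\|\phi_z(h)\|\le\sigma\|G\|$. Hence
$\Psi(z)\le\sqrt2\,\sigma\|G\|\le\sigma\Lambda^2/\delta_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Start with $Z'=\emptyset$. Let $\tau$ run in decreasing order through the numbers
$2^k\sigma\Lambda^7\le2^{d^2}$ with $k\ge0$. For each $\tau$, repeat the following
as long as possible:
\begin{quote}
if some $z\in X$ has $\Psi(z)\ge\tau$ and distance at least $\Lambda^{-3}$ from
$Z'$, add to $Z'$ a rational point of $X$ within distance $\sigma\Lambda^2/\tau$ of
such a $z$.
\end{quote}
By Lemma \ref{lem:psi}(ii), the point $z$ is within
$\sigma\Lambda^2/\tau\le\Lambda^{-5}$ of some $x_j$. So the point that is added is
within $2\sigma\Lambda^2/\tau\le\Lambda^{-4}$ of $x_j$. The distance condition
prevents a second point from being added near the same $x_j$. In particular, at
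most $r$ points are added.

Suppose that $|w_i|\ge\nu/\Lambda=\sigma\Lambda^{12}$. Let $\tau$ be the largest
threshold not exceeding $|w_i|\Lambda^{-5}$. By Lemma \ref{lem:psi}(i),
$\Psi(x_i)\ge\tau$. So, once this threshold has been processed, $Z'$ contains a
point within $\Lambda^{-3}$ of $x_i$. Since the $x_j$ are $\Lambda^{-1}$-separated,
this is the point attached to $x_i$. It was added at a threshold at least $\tau$,
so its distance from $x_i$ is at most
\[
2\sigma\Lambda^2/\tau\le4\sigma\Lambda^7/|w_i|\le(\nu/\Lambda)/|w_i| .
\]
For the indices with $|w_i|<\nu/\Lambda$ there is nothing more to check. Thus $Z'$
is $(\nu/\Lambda)$-accurate.

It remains to bound the cost. There are at most $r+1$ different spaces $I_z$. For
each of them, the positive Hermitian form $\|\phi_z(h)\|^2+\sigma^2\|h\|^2$ has a
rational matrix, which is computed by linear algebra. The number $\Psi(z)^{-2}$ is
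the value of the dual form on the evaluation at $z$. The variety $X$ is covered by
finitely many compact boxes in its affine charts. In each box, the conditions on
$z$ are a Boolean combination of polynomially many inequalities, of polynomial
degree and bit size, in $2n$ real variables. As $n$ is fixed, their solvability can
be decided in polynomial time \cite{Ren}. Bisecting the box
$O(d^2+|\log\nu|)$ times gives a rational point as required. \qed

\section{The decomposition algorithm}\label{sec:alg}

We return to the setting of Theorem \ref{thm:general}, and assume that $\eps<1$. Let
$\mu$ be an admissible law. Its image on $X$ has a continuous density $\bar p$ with
respect to $\vol$.

\subsection{The choice of the embedding}
We use two theorems of K\"ahler geometry. By Yau \cite{Yau}, every smooth positive
volume form on $X$ of total mass $\deg X$ equals $\omega^n$ for a K\"ahler form
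$\omega$ in the class $c_1(\mathcal O_X(1))$. By Tian \cite{Tian90}, every such
$\omega$ is a uniform limit, as $k\to\infty$, of forms $\frac1k s^*\omega_{FS}$,
where $s$ is the embedding given by a suitable basis of $H^0(X,\mathcal O_X(k))$.

Apply them to $(\deg X)\,\tilde p\vol$, where $\tilde p$ is a smooth positive
probability density with $\tilde p\ge(1-\eps/4)\bar p$. For large $k$ the basis
consists of restrictions of forms of degree $k$, and after a small perturbation
these are rational. We obtain a fixed rational embedding $s\colon X\to Y$ such that
\begin{equation}\label{eq:adapted}
\bar p\vol\ \le\ (1-\eps/4)^{-2}\,\frac{s^*\vol_Y}{\deg Y},
\qquad \deg Y=k^n\deg X .
\end{equation}
We say that $s$ is \emph{adapted} to $\mu$.

Write $d=kD+e$ with $0\le e<k$, and fix a coordinate $\lambda$ that does not vanish
identically on $X$. The tensor $f=\sum\ell_j^{\,d}$ induces a functional on the
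forms $\Phi$ of degree $D$ on the ambient space of $Y$:
\begin{equation}\label{eq:transfer}
f\bigl(\lambda^e\cdot(\Phi\circ s)\bigr)=\sum_jw_j\Phi(x_j),\qquad
x_j=\frac{s(\ell_j)}{|s(\ell_j)|},\quad w_j=\lambda(\ell_j)^e|s(\ell_j)|^D .
\end{equation}
The map $\Phi\mapsto\lambda^e\cdot(\Phi\circ s)$ has norm at most $C^d$.

\begin{prop}\label{prop:hyp}
Let $s$ be adapted to $\mu$. With high probability, the functional
\eqref{eq:transfer} satisfies all assumptions of section \ref{sec:step}, with
$(Y,D)$ in place of $(X,d)$, at all the levels $\nu=2^{D^2}\Lambda^{-j}$, $j\ge0$.
This remains true if we add $o(d^n)$ independent summands drawn from a fixed law
whose density is $O(e^{-|t|})$.
\end{prop}
\begin{proof}
With high probability, all $t_j=\log|\ell_j|$ are $O(\log d)$ and all
$|\lambda(\ell_j)|/|\ell_j|$ are at least $d^{-C}$. Then $\log|w_j|=O(d\log d)$,
which gives the bounds on the weights.

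By \eqref{eq:adapted}, the expected counting measure of the $x_j$, including the
added ones, is at most $(1-\eps/3)\frac{D^n}{(n+1)!}\vol_Y$. Also
$(a/D)^n\ge1-6\eps/100$. By rejection sampling, with high probability the $x_j$ are
therefore a subset of a uniform sample of at most $\theta\,r_a(Y)$ points of $Y$,
for a constant $\theta<1$. Theorem \ref{thm:AH} in degree $a$ gives (H1).

For (H2), put $L=\log\Lambda$, so that $R^2=O(L/d)$. Cover $Y$ by polynomially many
balls $B(y,R)$. Only polynomially many levels can have a nonempty band; at the
others we take $G_i=K_{x_i}^m$. Fix a level and a center $y$. Now $\log|w_j|$ is the
sum of $d\,t_j$ and a function of the point $[x_j]$. So, for a given point,
belonging to the band confines $t_j$ to an interval of length $O(L/d)$. As the
densities are bounded, the expected number of points of the band in $B(y,3R)$ is at
most
\[
Cd^nR^{2n}\,L/d\ \le\ CL^nd^{-1/(30n)} .
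\]
The right side grows like a positive power of $d$. By Chernoff's inequality, with
high probability the actual number is at most twice this bound, for all levels and
all $y$.

Fix $i$. Apply Lemma \ref{lem:small}(ii) to the points of the band in $B(y,3R)$
other than $x_i$, whenever their number obeys this bound. We get a form $h$ of
degree $s_0=O(Ld^{-1/(30n^2)})$ that is independent of $\ell_i$. Take $t=C\log d$
with $C$ large. A union bound over $i$, $y$ and the level shows that, with high
probability, we always have
\[
|h(x_i)|\ge e^{-Cs_0\log d}\ge\Lambda^{-1}.
\]
For a center $y$ with $x_i\in B(y,R)$, the form $G_i=hK_{x_i}^{m-s_0}/h(x_i)$
satisfies (H2).
\end{proof}

\begin{prop}\label{prop:list}
In the event of Proposition \ref{prop:hyp}, let $0<\eta<1$. From $s$ and an
approximation of $f$ with error at most $\eta2^{-d^3}$, one can compute a list that
consists of one rational point of $X$ within distance $\eta/4$ of each $[\ell_j]$.
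For large $d$, the time is bounded by a polynomial in $d+\log(1/\eta)$ that depends
only on $X$.
\end{prop}
\begin{proof}
Start from the empty set and apply Proposition \ref{prop:step} until
$\nu\le\eta2^{-2d^2}$. At that level every index belongs to $J$, and the errors are
at most $\eta2^{-d^2}$. The map $s$ is bi-Lipschitz, and we use the charts of $X$ as
charts of $Y$, so this gives the list.

Forms of degree $j$ on the ambient space of $Y$ enter the definition of $\Psi$ only
through their compositions with $s$, equipped with the quotient norm. The
reproducing kernel of this norm is $\langle s(x),s(y)\rangle^j$. Hence all the
linear algebra takes place in spaces of forms of degree at most $d$ on $\C^{M+1}$,
and the exponent in the running time does not depend on $s$.
\end{proof}

\subsection{The algorithm}
If $\mu$ is known, Proposition \ref{prop:list} and a least squares problem finish
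the work. Otherwise we try many embeddings, and recognize a correct list by hiding
some known summands among the unknown ones.

Let $\mu_0$ be the following law. Choose one of the boxes covering $X$ at random, a
uniform point of that box, a uniform phase, and $t$ with density $\frac12e^{-|t|}$.
This law can be sampled to any precision in polynomial time. Its density lies
between $ce^{-|t|}$ and $Ce^{-|t|}$, so that $\mu\le C\mu_0$. Put
\[
q=\Bigl\lfloor\frac{d^n}{\log d}\Bigr\rfloor,\qquad
u=\lceil\log^3d\rceil,\qquad \eta_1=2^{-b-d^3},\qquad \eta=\eta_1^u\,2^{-d^3}.
\]
We require the input with error at most $\eta2^{-3d^3}$. Fix an enumeration of all
finite tuples of rational forms of a common degree.

\begin{enumerate}
\item[S1.] Draw $q$ \emph{test vectors} from $\mu_0$, and add their $d$-th powers to
the input, with the same precision. Denote the exact sum by $f^+$.
\item[S2.] Round the coefficients to a randomly shifted grid of mesh
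$\eta2^{-2d^3}$.
\item[S3.] For each of the first $d$ tuples $s$, run the procedure of Proposition
\ref{prop:list} on the rounded tensor. Abandon it if it breaks down or exceeds the
time bound.
\item[S4.] Keep the lists that have $r+q$ points and contain a point within distance
$\eta/2$ of each test point.
\item[S5.] Among these, choose a list such that the span of the $d$-th powers of its
points is closest to the rounded tensor.
\item[S6.] Find the coefficients by least squares, discard the $q$ terms belonging
to the test points, and return the other $r$ terms.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The running time and the required number of input bits are polynomial in $d+b$. For
large $d$, an adapted embedding is among those tried. By Propositions
\ref{prop:hyp} and \ref{prop:list}, with high probability it produces a correct
list. This list survives S4, and its span is within $2^{O(d^2)}\eta$ of $f^+$. We
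must show that the list chosen in S5 is also correct.

Say that a list \emph{misses} a summand if it contains no point within $\eta$ of the
corresponding point of $X$. We claim that, with high probability, no list surviving
S4 misses more than $u$ summands. The mesh in S2 is exponentially larger than the
input error. So, with high probability, the result of S2 is the rounding of $f^+$
itself. We may therefore assume that the lists depend only on the shift and on the
unlabelled family of all the vectors.

Suppose for a moment that the numbers of original and of test vectors are
independent Poisson variables with means $r$ and $q$. Given the unlabelled family,
the labels are then independent. Since $\mu\le C\mu_0$, each vector is a test vector
with probability at least $c/\log d$. So the probability that one of the $d$ lists
misses more than $u$ summands, but no test summand, is at most
$d\exp(-cu/\log d)$. Conditioning on the two numbers being exactly $r$ and $q$
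multiplies this bound by $O(d^n)$. This proves the claim.

Let $\mathcal L$ be a list with $r+q$ points that misses at most $u$ summands.
Suppose that it has no point within $\eta_1$ of some $[\ell_i]$. We work on $Y$.
Choose for each summand that is not missed a point $x'_j$ of $\mathcal L$ within
$C\eta$ of $x_j$, and put $x'_j=x_j$ for the missed ones. The chosen points are
distinct, so at most $u$ points of $\mathcal L$ are left over. Take the form $g$ of
Lemma \ref{lem:perturb}. Multiply it by one linear form for each point left over,
vanishing at that point and equal to $1$ at $x_i$, and by a power of $K_{x_i}$. We
obtain a form $\Phi$ of degree $D$ with
\[
\Phi(x_i)=1,\qquad \|\Phi\|\le\Lambda^3(C/\eta_1)^u,
\]
which vanishes on $\mathcal L$ and satisfies $|\Phi(x_j)|\le Cd^2\eta\|\Phi\|$ for
all $j\ne i$. By \eqref{eq:transfer}, the distance from $f^+$ to the span of the
powers of $\mathcal L$ is at least
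\[
C^{-d}\,\frac{|\sum_jw_j\Phi(x_j)|}{\|\Phi\|}\ \ge\
2^{-O(d^2)}\eta_1^u-2^{O(d^2)}\eta .
\]
By the choice of $\eta$, this is much larger than the distance for the correct list.
Hence $\mathcal L$ is not chosen.

The chosen list therefore has a point within $\eta_1$ of each of the $r+q$ points
$[\ell_j]$. Since these are separated, the correspondence is a bijection. Each
$\ell_j^{\,d}$ is within $2^{O(d^2)}\eta_1$ of a multiple of the $d$-th power of its
list point. By Lemma \ref{lem:perturb} and \eqref{eq:transfer}, these powers,
normalized to length $1$, have a dual family of norm $2^{O(d^2)}$. So S6 recovers
every summand with error $2^{O(d^2)}\eta_1\le2^{-b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $X=\Pj^n$. With respect to $\vol$, the phase and $dt$, the density of the law
is a constant multiple of $p(\ell)e^{(2n+2)t}$. This is continuous and
$O(e^{-|t|})$, so the law is admissible. Since $r_{d,n}/r_d(\Pj^n)\to1$, Theorem
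\ref{thm:general} with $\eps/2$ in place of $\eps$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} J.~Alexander and A.~Hirschowitz, \emph{Polynomial interpolation in
several variables}, J. Algebraic Geom. \textbf{4} (1995), 201--222.

\bibitem{Ber} R.~J. Berman, \emph{Large deviations for Gibbs measures with singular
Hamiltonians and emergence of K\"ahler--Einstein metrics}, Comm. Math. Phys.
\textbf{354} (2017), 1133--1172.

\bibitem{BR} A.~Bernardi and K.~Ranestad, \emph{On the cactus rank of cubic forms},
J. Symbolic Comput. \textbf{50} (2013), 291--297.

\bibitem{BCMT} J.~Brachat, P.~Comon, B.~Mourrain and E.~Tsigaridas, \emph{Symmetric
tensor decomposition}, Linear Algebra Appl. \textbf{433} (2010), 1851--1872.

\bibitem{Capon} J.~Capon, \emph{High-resolution frequency-wavenumber spectrum
analysis}, Proc. IEEE \textbf{57} (1969), 1408--1418.

\bibitem{COV} L.~Chiantini, G.~Ottaviani and N.~Vannieuwenhoven, \emph{On generic
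identifiability of symmetric tensors of subgeneric rank}, Trans. Amer. Math. Soc.
\textbf{369} (2017), 4021--4042.

\bibitem{Dra} J.~Draisma, \emph{A tropical approach to secant dimensions}, J. Pure
Appl. Algebra \textbf{212} (2008), 349--363.

\bibitem{Gal} M.~Ga{\l}\c{a}zka, \emph{Vector bundles give equations of cactus
varieties}, Linear Algebra Appl. \textbf{521} (2017), 254--262.

\bibitem{GKT} F.~Gesmundo, L.~Kayser and S.~Telen, \emph{Hilbert functions of
chopped ideals}, arXiv:2307.02560.

\bibitem{Hor} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several
Variables}, 3rd ed., North-Holland, 1990.

\bibitem{IK} A.~Iarrobino and V.~Kanev, \emph{Power Sums, Gorenstein Algebras, and
Determinantal Loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{JB} A.~Joseph and A.~R. Barron, \emph{Fast sparse superposition codes have
near exponential error probability for $R<\mathcal C$}, IEEE Trans. Inform. Theory
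\textbf{60} (2014), 919--942.

\bibitem{KMW} P.~K. Kothari, A.~Moitra and A.~S. Wein, \emph{Overcomplete tensor
decomposition via Koszul--Young flattenings}, Proc. 66th FOCS (2025), 1871--1882.

\bibitem{LMR} A.~Laface, A.~Massarenti and R.~Rischter, \emph{Decomposition
algorithms for tensors and polynomials}, arXiv:2107.04097.

\bibitem{LP} A.~Laface and E.~Postinghel, \emph{Secant varieties of Segre--Veronese
embeddings of $(\Pj^1)^r$}, Math. Ann. \textbf{356} (2013), 1455--1470.

\bibitem{MSS} T.~Ma, J.~Shi and D.~Steurer, \emph{Polynomial-time tensor
decompositions with sum-of-squares}, Proc. 57th FOCS (2016), 438--446.

\bibitem{OO} L.~Oeding and G.~Ottaviani, \emph{Eigenvectors of tensors and
algorithms for Waring decomposition}, J. Symbolic Comput. \textbf{54} (2013), 9--35.

\bibitem{Ren} J.~Renegar, \emph{On the computational complexity and geometry of the
first-order theory of the reals. Part I}, J. Symbolic Comput. \textbf{13} (1992),
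255--299.

\bibitem{SLK} B.~Shi, J.~Lindberg and J.~Kileel, \emph{Efficient tensor
decomposition via moment matrix extension}, arXiv:2506.22564.

\bibitem{Spec} \emph{Tensor decomposition beyond the spectral threshold}, preprint,
arXiv:2612.07768.

\bibitem{Tian87} G.~Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler
manifolds with $C_1(M)>0$}, Invent. Math. \textbf{89} (1987), 225--246.

\bibitem{Tian90} G.~Tian, \emph{On a set of polarized K\"ahler metrics on algebraic
manifolds}, J. Differential Geom. \textbf{32} (1990), 99--130.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31}
(1978), 339--411.

\end{thebibliography}

\end{document}
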